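\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The energy-critical NLS on Zoll manifolds and products]{Global regularity for the energy-critical NLS on Zoll manifolds and on $\Sigma\times\mathbb{S}^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing quintic Schr\"odinger equation is globally well-posed in $H^1$, for data of any size, on every three-dimensional Zoll manifold and on the product of a circle with an arbitrary closed surface. Uniqueness holds in $C(\R:H^1)$ with no further condition. Both results follow from a criterion which involves the linear flow at frequency $N$ only up to time $1/\log N$. For general products we verify it with the help of a recent estimate of Xu, Yang and Zhang on the circle.
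\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the defocusing energy-critical equation
\begin{equation}\label{NLS}
(i\partial_t-\Delta_M)u+|u|^4u=0
\end{equation}
on a smooth closed connected Riemannian manifold $M$ of dimension three. By a \emph{solution} on an interval $I$ we mean any $u\in C(I:H^1(M))$ which satisfies \eqref{NLS} in the sense of distributions.

On $\R^3$, global well-posedness is the theorem of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}. On closed manifolds, Burq, G\'erard and Tzvetkov treated the cubic equation in general \cite{BGT1}, and subquintic equations on $\Sp^3$ and $\Sp^2\times\Sp^1$ \cite{BGT2}. For \eqref{NLS}, small data were handled on $\T^3$ by Herr, Tataru and Tzvetkov \cite{HTT}, on Zoll manifolds by Herr \cite{He}, and on $\Sp^2\times\Sp^1$ by Herr and Strunk \cite{HS}. Large data were handled on tori by Ionescu and Pausader \cite{IP} (see also \cite{St,Kw}), and on the round sphere by Pausader, Tzvetkov and Wang \cite{PTW}. The last paper leaves Zoll manifolds and $\Sp^2\times\Sp^1$ as open problems, and the second of these is still listed as open in \cite{DZZ}. We settle both, and we allow any surface in place of $\Sp^2$.

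\begin{theorem}\label{Main}
Assume that $M$ is either
\begin{itemize}
\item[(a)] a Zoll manifold, that is, its geodesic flow is periodic, or
\item[(b)] a Riemannian product $\Sigma\times\Sp^1$ of any closed surface $\Sigma$ and a circle of any length.
\end{itemize}
Then for every $u_0\in H^1(M)$ there is a solution $u\in C(\R:H^1)$ of \eqref{NLS} with $u(0)=u_0$. It is the only such solution on any interval containing $0$, and it conserves mass and energy. The map $u_0\mapsto u$ is continuous from $H^1$ to $C([-T,T]:H^1)$ for every $T$. If $u_0\in H^s$ with $s>1$, then $u\in C(\R:H^s)$.
\end{theorem}

In case (b) there is no assumption on the geodesic flow or the spectrum of $\Sigma$, and we know of no earlier well-posedness result in $H^1$ for general $\Sigma$, even for small data. This case uses one result from a recent preprint \cite{XYZ}, stated as Theorem \ref{Circle}. Case (a) and the case of the standard $\Sp^2\times\Sp^1$ do not depend on it. On $\Sp^3$ the theorem adds unconditional uniqueness to \cite{PTW}, where solutions lie in an auxiliary space. On $\T^3$ unconditional uniqueness is due to Chen and Holmer \cite{CH}; see also \cite{CHS} for weak solutions.

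\medskip

The authors of \cite{PTW} point out that no general result was available, even assuming a good linear theory. We deduce Theorem \ref{Main} from such a result. In Definition \ref{Adm} we call $M$ \emph{admissible} if free waves of frequency $N$ satisfy a trilinear estimate, an inverse $L^6$ estimate and an extinction estimate on time intervals of length $1/\log N$.

\begin{theorem}\label{Criterion}
The conclusions of Theorem \ref{Main} hold on every admissible manifold.
\end{theorem}

Since the time scale shrinks with the frequency, these estimates do not give a contraction in $H^1$. We work instead with an arbitrary solution and count the times at which its dyadic pieces nearly saturate Bernstein's inequality. An induction on time scales shows that this count controls the solution. We then bound the count in terms of the $H^1$ norm, in the spirit of Bourgain's argument \cite{Bo2}. Concentration points fall into groups, each described by one solution on $\R^3$. The theorem of \cite{CKSTT} bounds the size of a group. By extinction, each group takes a fixed amount of energy from the initial data, and this bounds the number of groups. Uniqueness and existence in $H^1$ follow by an argument of Yudovich type, as for the cubic equation in \cite{BGT1}.

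Euclidean frames and extinction come from \cite{IP,PTW}. Weak limits of nonlinear solutions replace perturbation theory in Kwak's work on tori \cite{Kw}. The time scale $1/\log N$ was exploited for mass-critical equations by Herr and Kwak \cite{HK} and in \cite{XYZ}.

On $\Sigma\times\Sp^1$, treating the variable in $\Sigma$ as a parameter, as in \cite{TV}, gives the $L^6$ estimate with no room to spare. The gains that we need come from the dispersion on $\Sigma$ up to time $1/N$, which holds on every surface.

\medskip

We do not reach the natural final statement, global well-posedness on every closed three-manifold. By Theorem \ref{Criterion} it would follow from linear estimates up to time $1/\log N$, but in general these are known only up to time $1/N$. The cubic equation on $\Sp^4$ is not addressed either.

Section \ref{SecNot} fixes the notation and the linear hypotheses. Section \ref{SecLoc} contains the local theory and Section \ref{SecProf} the Euclidean limits. Theorem \ref{Criterion} is proved in Section \ref{SecGWP}. In Section \ref{SecLin} we verify the hypotheses and obtain Theorem \ref{Main}.

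\section{Notations and preliminaries}\label{SecNot}

Let $L=1-\Delta_M$ and $F(z)=|z|^4z$. After multiplication of $u$ by $e^{it}$, equation \eqref{NLS} becomes
\[
(i\partial_t+L)u+F(u)=0,
\]
and we use this form. We set $\|f\|_{H^s}=\|L^{s/2}f\|_{L^2}$ and $\mathcal{E}(f)=\frac12\|f\|_{H^1}^2+\frac16\|f\|_{L^6}^6$. A \emph{free wave} is a function $e^{itL}f$, and its norm is $\|f\|_{L^2}$. The letters $K,N$ denote dyadic numbers, at least $1$ except on $\R^3$, and
\[
\ell(N)=1+\log_2N.
\]

\subsection{Spectral multipliers}
Fix an even $\eta\in C_c^\infty([-2,2])$ with $0\le\eta\le1$ and $\eta=1$ on $[-1,1]$. Let $P_{\le N}=\eta(\sqrt L/N)$, $P_N=P_{\le N}-P_{\le N/2}$, with $P_{\le 1/2}=0$, and $u_N=P_Nu$. A function \emph{has frequency $N$} if its spectrum with respect to $\sqrt L$ lies in $[N/2,2N]$.

For $\chi\in C_c^\infty(\R)$, the kernel $k_N$ of $\chi(L/N^2)$ satisfies
\begin{equation}\label{Ker}
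|k_N(x,y)|\lesssim_m N^3\langle Nd(x,y)\rangle^{-m}.
\end{equation}
In normal coordinates dilated by $N$, the function $N^{-3}k_N$ converges locally uniformly to the kernel of $\chi(-\Delta_{\R^3})$. Both statements are uniform in the center of the coordinates and for $\chi$ in bounded subsets of $C_c^\infty$; see \cite[Proposition 2.1]{BGT1}. Bernstein's inequalities follow.

There is a dyadic constant $\Gamma$ such that, if $f_0$ has frequency $N$ and $f_1,\dots,f_5$ have spectrum in $[1,2N/\Gamma]$, then
\begin{equation}\label{Prod}
\Big|\int_M f_0f_1\cdots f_5\Big|\lesssim_m N^{-m}\prod_{i=0}^5\|f_i\|_{L^2}.
\end{equation}
For four factors this is \cite[Lemma 3.3]{He}, which is valid on any closed manifold (see \cite[Section 3]{HS}). For six factors, use it once to discard the high frequencies of $f_1f_2f_3$, and once more for what remains.

\subsection{Linear analysis}

\begin{definition}\label{Adm}
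The manifold $M$ is admissible if the following hold, uniformly over free waves $v,w$ of frequencies $K,N$ and of norm at most $1$.

{\rm(L1)} There is $\delta>0$ such that, if $N\ge K$ and $|I|\le1/\ell(K)$,
\[
\|v^2w\|_{L^2(I\times M)}\lesssim K^2\Big(\frac KN+\frac1K\Big)^\delta .
\]

{\rm(L2)} For every $\eps>0$ there are $\lambda,\tau>0$ such that, if $|I|\le\tau/\ell(K)$,
\[
\big\|v\mathbf 1_{\{|v|\le\lambda K^{3/2}\}}\big\|_{L^6(I\times M)}\le\eps K^{2/3}.
\]

{\rm(L3)} We have
\[
\lim_{T\to\infty}\limsup_{N\to\infty}\ \sup_{TN^{-2}\le|t|\le1/(T\ell(N))}N^{-3}\|P_Ne^{itL}\|_{L^1\to L^\infty}=0.
\]
\end{definition}

In Sections \ref{SecLoc}--\ref{SecGWP} we assume that $M$ is admissible.

\medskip

{\bf Function spaces.} We use the variation norm of \cite{KoTa,HHK}. For a right-continuous $w:J\to L^2$, let
\[
\|w\|_{V(J)}=\sup_{t\in J}\|w(t)\|_{L^2}+\sup_{t_0<t_1<\dots}\Big(\sum_j\|e^{-it_{j+1}L}w(t_{j+1})-e^{-it_jL}w(t_j)\|_{L^2}^2\Big)^{\frac12}.
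\]
Let $\W_N(J)$ be the set of such $w$ with frequency $N$ and $\|w\|_{V(J)}\le1$. Every $w\in\W_N(J)$ is a uniformly convergent sum
\begin{equation}\label{Step}
w=\sum_{m\ge0}w^{(m)},
\end{equation}
where $J$ can be cut into $O(4^m)$ intervals on each of which $w^{(m)}$ is a free wave of frequency $N$ and norm $O(2^{-m})$. To see this, approximate $e^{-itL}w$ by the step function which is updated whenever the error reaches $2^{-m}$, and take successive differences.

If $(i\partial_t+L)u=G$ with $G\in C(J:H^{-1})$ and $t_0\in J$, then Duhamel's formula and duality in $\ell^2(L^2)$ give
\begin{equation}\label{Dual}
\|u_K\|_{V(J)}\lesssim\|u_K(t_0)\|_{L^2}+\sup_{w\in\W_K(J)}\Big|\int_J\langle G,w\rangle\,dt\Big|.
\end{equation}

\section{Local theory}\label{SecLoc}

\subsection{Nonlinear estimates}
When $J$ is understood, write $\|a\|_p=\|a\|_{L^p(J\times M)}$ and
\[
\|a\|_w=\Big(\int_J\int_M|a|^4|w|^2\Big)^{\frac14}.
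\]
With a smaller $\delta\in(0,1]$, let $\gamma(K,N)=(N/K)^\delta$ if $N\le K$, and $\gamma(K,N)=(K/N+1/K)^\delta$ if $N>K$. Note that $\sum_K\gamma(K,N)\lesssim1$.

\begin{lemma}\label{Transfer}
If $|J|\le1/\ell(K)$, $a\in\W_K(J)$ and $w\in\W_N(J)$, then
\[
\|a\|_6\lesssim K^{2/3},\qquad\|a\|_w\lesssim K\gamma(K,N).
\]
\end{lemma}

\begin{proof}
Taking $w=v$ in (L1) gives the first bound for free waves. Hence $\|a^{(m)}\|_6\lesssim2^{-2m/3}K^{2/3}$ in \eqref{Step}, and the first bound follows. For $N\le K$ the second is then H\"older's inequality.

Let $N>K$ and $\kappa=K/N+1/K$. Since $4^m2^{-4m}$ decays geometrically, \eqref{Step} reduces us to the case where $a=v$ is a free wave. We have
\[
\|v^2w^{(m)}\|_2\lesssim K^2\min(\kappa^\delta,2^{-m/2}\kappa^{-1}).
\]
The first bound comes from (L1). The second comes from the $L^6$ estimate if $N\le K^2$, and from $\|v\|_\infty\lesssim K^{3/2}$ if $N>K^2$. Summing in $m$ costs a factor $\log(4/\kappa)$, which is absorbed by decreasing $\delta$.
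\end{proof}

For $u\in C(J:H^1)$ we define
\begin{gather*}
b_K(J)=K\|u_K\|_{V(J)},\qquad B_N(J)=\Big(\sum_{K\le N}b_K(J)^2\Big)^{\frac12},\\
[u]_{N,J}=\sup_{N_1}\sup_{w\in\W_{N_1}(J)}\sum_{K\le N}\|u_K\|_w .
\end{gather*}
Let $|J|\le1/\ell(N)$. Then Lemma \ref{Transfer} gives
\begin{equation}\label{Coef}
[u]_{N,J}\lesssim\max_{K\le N}b_K(J).
\end{equation}
More precisely, for $w\in\W_{N_1}(J)$ and $R\ge1$,
\begin{equation}\label{Three}
\sum_{K\le N}\|u_K\|_w\lesssim B_N(J)\big(R^{-\delta}+R^{\frac12}|J|^{\frac14}\big)+\sum_{\substack{K\le N\\ N_1/R\le K\le RN_1}}\|u_K\|_6\|w\|_6^{\frac12}.
\end{equation}
Here we used Bernstein's inequality for $K\le R$, H\"older's inequality for $N_1/R\le K\le RN_1$, and Lemma \ref{Transfer} otherwise.

Given $\lambda>0$, we measure concentration at frequency $K$ by
\[
n_K(J)=K^2\big|\{t\in J:\|u_K(t)\|_{L^\infty}>\lambda K^{1/2}\}\big|.
\]
If $J$ is compact, then $u(J)$ is compact in $H^1$, so $n_K(J)=0$ for all large $K$.

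\begin{lemma}\label{Small}
Given $B\ge1$ and $\eps\in(0,1)$, there are $\lambda>0$ and $\tau_0\in(0,\eps)$ such that $[u]_{N,J}\le\eps$ whenever $B_N(J)\le B$, $|J|\le\tau_0/\ell(N)$ and $n_K(J)\le\tau_0$ for all $K\le N$.
\end{lemma}

\begin{proof}
In \eqref{Three}, first choose $R$ large. If the last sum is not empty, then $\|w\|_6\lesssim_RN_1^{2/3}$. So it suffices to make $K^{-2/3}\|a\|_6$ as small as we wish, uniformly in $K\le N$, where $a=Ku_K/B\in\W_K(J)$.

The terms $m>m_0$ of \eqref{Step} contribute $O(2^{-2m_0/3})$. The other terms involve $O(4^{m_0})$ free waves. Let $\Omega\subset J\times M$ be the set where one of these exceeds $\lambda_1K^{3/2}$. By (L2) we can choose $\lambda_1$ and $\tau_0$ so that their total contribution outside $\Omega$ is at most $2^{-m_0}$. The $L^6$ estimate gives $|\Omega|\le C(m_0,\lambda_1)K^{-5}$. At the times not counted by $n_K$ we have $|a|\le\lambda K^{3/2}$, so this part of $\Omega$ contributes at most $C(m_0,\lambda_1)\lambda$. The times counted by $n_K$ contribute $O(\tau_0^{1/6})$, because $\|a(t)\|_{L^6}\lesssim K$. We choose $m_0$, then $\lambda_1$, then $\lambda$ and $\tau_0$.
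\end{proof}

For $u^1,\dots,u^5\in C(J:H^1)$, some of which may be conjugated, let
\[
\Pi_N=\prod_{i=1}^5P_{\le N}u^i-\prod_{i=1}^5P_{\le N/2}u^i .
\]
Then $\sum_N\Pi_N=u^1\cdots u^5$ in $L^{6/5}(M)$. In particular this decomposes $F(u)$.

\begin{lemma}\label{Multi}
Let $w\in\W_K(J)$ and $\Lambda_N=\int_J\langle\Pi_N,w\rangle\,dt$. Then
\begin{align}
\Big|\sum_{N\le K/\Gamma}\Lambda_N\Big|&\lesssim_m|J|K^{-m}\prod_i\|u^i\|_{L^\infty L^2},\label{M1}\\
|\Lambda_N|&\lesssim\sum_i\|u^i_N\|_{V(J)}\prod_{j\ne i}\Big([u^j]_{N,J}\sum_{K'\le N}\|u^j_{K'}\|_w\Big)^{\frac12}\label{M2}\\
&\le\sum_i\|u^i_N\|_{V(J)}\prod_{j\ne i}[u^j]_{N,J}.\notag
\end{align}
If the product is $F(u)$ and $\|u\|_{L^\infty H^1}\le E$, then
\begin{equation}\label{M3}
|\Lambda_N|\lesssim|J|K^{3/2}N^{-1/10}E^5 .
\end{equation}
If in addition $N\ge\Gamma K$ and $|J|\le1/\ell(K)$, then
\begin{equation}\label{M4}
|\Lambda_N|\lesssim KN^{-2}\gamma(K,N)B_N(J)^2[u]_{N,J}^3+|J|N^{-2}E^5 .
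\end{equation}
\end{lemma}

\begin{proof}
The first bound is \eqref{Prod}. Next, $\Pi_N$ is a sum of five products, each made of one factor $u^i_N$ and four factors $P_{\le N}u^j$ or $P_{\le N/2}u^j$. H\"older's inequality gives
\begin{equation}\label{Hol}
\int_J\int_M|a_1a_2a_3a_4zz'|\le\prod_{j=1}^4\|a_j\|_z^{\frac12}\|a_j\|_{z'}^{\frac12}.
\end{equation}
With $z=u^i_N$ and $z'=w$ this proves \eqref{M2}. For \eqref{M3}, use $\|w\|_\infty\lesssim K^{3/2}$ and $\|u_N(t)\|_{L^5}\lesssim N^{-1/10}E$.

For \eqref{M4}, split each of the four factors into $P_{\le N/\Gamma}u$ and pieces $u_{N'}$ with $N/\Gamma<N'\le N$. The term with four low factors is handled by \eqref{Prod}, with $f_0=u_N$. In the other terms we apply \eqref{Hol} with $z=u_N$, $z'=u_{N'}$ and $a_4=w$, and we estimate $w$ by Lemma \ref{Transfer}.
\end{proof}

\subsection{Concentration controls the solution}
Given $\lambda$ and $\tau_0$, define absolutely continuous measures on the time axis by
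\[
\nu_N(J)=\frac2{\tau_0}\Big(\ell(N)|J|+\sum_K\min(1,N/K)\,n_K(J)\Big).
\]
They satisfy $\nu_N\le\nu_{N'}\le(N'/N)\nu_N$ for $N\le N'$.

\begin{proposition}\label{Apriori}
For $E\ge1$ there are $B=B(E)$ and $\eps_0(E)>0$ with the following property. Let $\eps\le\eps_0$, and let $\lambda,\tau_0$ be given by Lemma \ref{Small}. Let $u$ be a solution on a compact interval $I$ with $\|u\|_{L^\infty H^1}\le E$. If $J\subset I$ is an interval and $\nu_N(J)\le1$, then
\[
B_N(J)\le B,\qquad[u]_{N,J}\le\eps .
\]
\end{proposition}

\begin{proof}
Let $\nu_N^\theta(J)=\nu_N(J)+\theta N^2|J|$. Denote by $\mathcal P(\theta)$ the statement that $\nu^\theta_N(J)\le2$ implies $B_N(J)\le B$, for all $N$ and $J$. By Lemma \ref{Small}, we then also have $[u]_{N,J}\le\eps$. It suffices to prove $\mathcal P(\theta)$ for arbitrarily small $\theta$.

Since $\|P_KF(u)\|_{L^2}\lesssim KE^5$, we have $B_N(J)\lesssim E+N^2|J|E^5$. Thus $\mathcal P(E^4)$ holds if $B$ is a large multiple of $E$.

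Assume $\mathcal P(\theta)$, and let $\nu_N^{\theta/2}(J)\le2$. For $N'\ge N$ we have $\nu^\theta_{N'}(J)\le4(N'/N)^2$. So $J$ can be cut into $O((N'/N)^2)$ intervals $J'$ on which
\[
|J'|\le1/\ell(N'),\qquad B_{N'}(J')\le B,\qquad[u]_{N',J'}\le\eps .
\]
We estimate $b_K(J)$, $K\le N$, by \eqref{Dual}, writing $F(u)=\sum_{N'}\Pi_{N'}$.

By \eqref{M1} and \eqref{M3}, the ranges $N'\le K/\Gamma$ and $N'>(\Gamma N)^{40}$ contribute $O(|J|E^5/K)$. For $K/\Gamma<N'\le\Gamma N$ we use \eqref{M2} on the $O(1)$ intervals $J'$ associated with $\Gamma N$. This contributes
\[
O\Big(\eps^4\sum_{J'}\sum_{K/\Gamma<N'\le\Gamma N}\frac K{N'}b_{N'}(J')\Big).
\]
In the remaining range we use \eqref{M4} on the intervals associated with $N'$. Up to another $O(|J|E^5/K)$, this contributes at most a constant times
\[
\eps^3B^2\sum_{\Gamma N<N'\le(\Gamma N)^{40}}\frac{N'^2}{N^2}\frac{K^2}{N'^2}\gamma(K,N')\lesssim\eps^3B^2\frac{K^2}{N^2}\big(1+K^{-\delta}\ell(N)\big)\lesssim\eps^3B^2\frac KN .
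\]
Summing squares over $K\le N$, we obtain
\[
B_N(J)\le C_0\big(E+\tau_0E^5+\eps^4B+\eps^3B^2\big),
\]
where $C_0$ depends only on $M$. If $B\ge2C_0E$ and $\eps_0$ is small, this is at most $B$. Hence $\mathcal P(\theta/2)$ holds.
\end{proof}

\section{Profiles}\label{SecProf}

A \emph{$\lambda$-peak} of a function $u$, on $M$ or on $\R^3$, is a triple $(K,t,x)$ with $|P_Ku(t,x)|\ge\lambda K^{1/2}$. On $\R^3$ we use homogeneous projections, with $K\in2^{\mathbb Z}$. A family of peaks is \emph{separated} if the times of any two peaks with the same $K$ differ by at least $K^{-2}$.

\subsection{Euclidean solutions}

\begin{theorem}[\cite{CKSTT}]\label{Euc}
If $\|U_0\|_{\dot H^1(\R^3)}\le E$, then $(i\partial_t-\Delta)U+F(U)=0$ has a solution $U\in C(\R:\dot H^1)$ with data $U_0$ such that
\[
\|U\|_{L^{10}_{t,x}}+\|\nabla U\|_{L^{10/3}_{t,x}\cap L^\infty_tL^2_x}\le C(E).
\]
It scatters in $\dot H^1$ as $t\to\pm\infty$.
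\end{theorem}

\begin{lemma}\label{EucPeaks}
Let $U$ be as in Theorem \ref{Euc}.

(i) A separated family of $\lambda$-peaks of $U$ has at most $C(E,\lambda)$ elements.

(ii) Let $\alpha\in[-\infty,\infty)$, and let $U_{\rm lin}$ be the linear solution which agrees with $U$ at time $\alpha$, in the sense of scattering if $\alpha=-\infty$. If $U$ has a $\lambda$-peak, then $U_{\rm lin}$ has a $2c$-peak, where $c=c(E,\lambda)>0$.
\end{lemma}

\begin{proof}
We have $|\nabla P_KU|\lesssim_EK^{3/2}$ and $|\partial_tP_KU|\lesssim_EK^{5/2}$. Thus each peak of a separated family contributes at least $c(E,\lambda)$ to $\sum_K\|P_KU\|_{L^{10}}^{10}\lesssim\|U\|_{L^{10}}^{10}$. This proves (i), and shows in (ii) that $\|U\|_{L^{10}}\gtrsim_{E,\lambda}1$.

On an interval with endpoint $\alpha$, Strichartz estimates give
\[
\|U-U_{\rm lin}\|_{L^{10}}\lesssim\|\nabla F(U)\|_{L^{10/7}}\lesssim_E\|U\|_{L^{10}}^4 .
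\]
By a continuity argument, $\|U_{\rm lin}\|_{L^{10}}\gtrsim_{E,\lambda}1$. We conclude by the refined Strichartz inequality \cite{Ke,KV}, which bounds this norm by $C(E)$ times a positive power of $\sup_KK^{-1/2}\|P_KU_{\rm lin}\|_{L^\infty_{t,x}}$.
\end{proof}

\subsection{Frames}
Fix $E,\eps,\lambda,\tau_0$ as in Proposition \ref{Apriori}. Let $u_k$ be solutions on compact intervals $J_k$, with left endpoints $a_k$, and let $\|u_k\|_{L^\infty H^1}\le E$. We assume that for some dyadic numbers $N_k$ and some constant $A'$,
\begin{equation}\label{Seq}
|J_k|\ell(N_k)\to0,\qquad\nu_N(J_k)\le A'\Big(1+\frac{\ell(N)}{\ell(N_k)}\Big)\quad\text{for all }N,k,
\end{equation}
where $\nu_N$ is computed from $u_k$.

A \emph{frame} is a sequence $(K_k,t_k,x_k)$ with $K_k\to\infty$, $K_k=O(N_k)$ and $\operatorname{dist}(t_k,J_k)=O(K_k^{-2})$. Two frames are \emph{equivalent} if
\[
|\log(K_k/K_k')|+K_k^2|t_k-t_k'|+K_kd(x_k,x_k')
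\]
is bounded, and \emph{orthogonal} if this quantity tends to infinity.

\begin{proposition}\label{Limit}
Let $(K_k,t_k,x_k)$ be a frame of $\lambda$-peaks of $u_k$, with $t_k\in J_k$ and $K_k^2|J_k|\ge1$. The following hold along a subsequence.

(i) There is a solution $U$ as in Theorem \ref{Euc} such that
\begin{equation}\label{Conv}
K_k^{-\frac12}\Big[P_{\rho K_k}e^{i\sigma_kK_k^{-2}L}u_k\Big(t_k+\frac{s_k}{K_k^2}\Big)\Big]\Big(\exp_{x_k}\frac{z_k}{K_k}\Big)\to\big[P_\rho e^{-i\sigma\Delta}U(s)\big](z)
\end{equation}
whenever $\rho\in2^{\mathbb Z}$, $(s_k,\sigma_k,z_k)\to(s,\sigma,z)$ and $t_k+s_kK_k^{-2}\in J_k$.

(ii) There is an equivalent frame which consists of $c$-peaks of the free waves $e^{i(t-a_k)L}u_k(a_k)$, where $c=c(E,\lambda)$ does not depend on $A'$.
\end{proposition}

\begin{proof}
(i) Let $U_k(s,z)=K_k^{-1/2}u_k(t_k+sK_k^{-2},\exp_{x_k}(z/K_k))$. We may assume that the rescaled time intervals converge to an interval $J_\infty$ with endpoints $\alpha<\beta$, and we extend $U_k$ by constants in time. Then $U_k$ is bounded in $L^\infty H^1_{loc}$ and $\partial_sU_k$ is bounded in $L^\infty H^{-1}_{loc}$. Along a subsequence, $U_k$ converges in $L^5_{loc}(\R^3)$, locally uniformly in time. The limit $U$ is weakly continuous in $\dot H^1$, has norm at most $E$, and solves the Euclidean equation on $J_\infty$. Now \eqref{Conv} follows from \eqref{Ker} and the convergence of the rescaled kernels.

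By \eqref{Seq}, $J_k$ is a union of $O(A')$ intervals with $\nu_{N_k^2}\le1$. On each of them $\|P_Ku_k\|_{10}\lesssim b_K$ for $K\le N_k^2$, by interpolation between $L^6$ and $L^\infty$. Proposition \ref{Apriori} and Fatou's lemma give $\sum_\rho\|P_\rho U\|^2_{L^{10}(J_\infty\times\R^3)}<\infty$. Hence $U\in L^{10}(J_\infty\times\R^3)$.

Let $U'$ be the solution of Theorem \ref{Euc} with $U'(0)=U(0)$. Since $F(U)$ and $F(U')$ lie in $L^\infty L^{6/5}$, the endpoint Strichartz estimate \cite{KeTa} shows that $U-U'\in L^{10/3}_{t,x}$ on bounded intervals. On an interval where the two solutions agree at one time,
\[
\|U-U'\|_{L^{10/3}}\lesssim\big(\|U\|_{L^{10}}^4+\|U'\|_{L^{10}}^4\big)\|U-U'\|_{L^{10/3}} .
\]
Therefore $U=U'$ on $J_\infty$.

(ii) By \eqref{Conv}, $U$ has a $\lambda$-peak. Let $(\rho,\sigma,z)$ be the $2c$-peak of $U_{\rm lin}$ given by Lemma \ref{EucPeaks}, and set
\[
K_k'=\rho K_k,\qquad t_k'=t_k+\sigma K_k^{-2},\qquad x_k'=\exp_{x_k}(z/K_k).
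\]
If $\alpha$ is finite, we conclude by applying \eqref{Conv} at the time $a_k$.

If $\alpha=-\infty$, we apply \eqref{Conv} with $s=-T$. By scattering, for large $T$ and then large $k$, the new frame consists of $\frac32c$-peaks of the free waves which agree with $u_k$ at time $t_k-TK_k^{-2}$. Put $J_k^T=[a_k,t_k-TK_k^{-2}]$ and
\[
w_k(t)=(K_k')^{-3/2}e^{i(t-t_k')L}P_{K_k'}\delta_{x_k'} .
\]
This is a free wave of norm $O(1)$. By Duhamel's formula it remains to prove
\begin{equation}\label{Ext}
\lim_{T\to\infty}\limsup_{k\to\infty}K_k'\Big|\int_{J_k^T}\langle F(u_k),w_k\rangle\,dt\Big|=0 .
\end{equation}
By (L3), $(K_k')^{-3/2}\|w_k\|_{L^\infty(J_k^T\times M)}$ tends to zero in this iterated limit. By (L2) and \eqref{Seq}, so does $(K_k')^{-2/3}\|w_k\|_{L^6(J_k^T\times M)}$.

Write $F(u_k)=\sum_N\Pi_N$. The terms $N\le K_k'/\Gamma$ are negligible by \eqref{M1}. For the other $N$, \eqref{Seq} allows us to cut $J_k^T$ into $O_{A'}((N/K_k')^{1/2})$ intervals with $\nu_N\le1$. By Proposition \ref{Apriori} and \eqref{M2}, the terms $N>RK_k'$ contribute $O_{A',E}(R^{-1/2})$ to \eqref{Ext}. For fixed $R$, there remain boundedly many terms and intervals. Each contributes zero in the limit, by the first line of \eqref{M2}, by \eqref{Three}, and by the smallness of $|J_k|$ and of $w_k$ in $L^6$. Letting $R\to\infty$ proves \eqref{Ext}.
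\end{proof}

\begin{lemma}\label{Bessel}
If $m$ pairwise orthogonal frames consist of $c$-peaks of the free waves $e^{i(t-a_k)L}u_k(a_k)$, then $m\lesssim E^2/c^2$.
\end{lemma}

\begin{proof}
To a frame associate $e_k=K_k^{-1/2}L^{-1}P_{K_k}e^{i(a_k-t_k)L}\delta_{x_k}$. Then $\|e_k\|_{H^1}\lesssim1$ and $|\langle u_k(a_k),e_k\rangle_{H^1}|\ge c$. For two frames,
\[
|\langle e_k,e_k'\rangle_{H^1}|=(K_kK_k')^{-\frac12}\big|\big(L^{-1}P_{K_k}P_{K_k'}e^{i(t_k-t_k')L}\big)(x_k,x_k')\big| .
\]
This vanishes unless $K_k\simeq K_k'$, in which case $|t_k-t_k'|\ell(K_k)\to0$. Along a subsequence on which $K_k^2|t_k-t_k'|\to\infty$, it tends to zero by (L3), because $K_k^2L^{-1}P_{K_k'}$ is bounded on $L^1$. Along a subsequence on which $K_k^2|t_k-t_k'|$ is bounded, we have $K_kd(x_k,x_k')\to\infty$, and it tends to zero by \eqref{Ker}. Bessel's inequality finishes the proof.
\end{proof}

\section{Global existence}\label{SecGWP}

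\subsection{Counting the peaks}

\begin{proposition}\label{Count}
Let $E\ge1$, $B=B(E)$ and $\eps>0$. There is $C=C(E,\eps)$ with the following property. Let $u$ be a solution on a compact interval $I$ with $\|u\|_{L^\infty H^1}\le E$. For every $N$, every interval $J\subset I$ can be cut into at most $C(1+|J|\ell(N))$ intervals $J'$ such that
\begin{equation}\label{Good}
|J'|\le1/\ell(N),\qquad B_N(J')\le B,\qquad[u]_{N,J'}\le\eps .
\end{equation}
\end{proposition}

\begin{proof}
We may assume $\eps\le\eps_0$, and we take $\lambda,\tau_0$ as in Proposition \ref{Apriori}. For $\tau\le1$ let
\[
\Phi_u(\tau)=\sup_N\ \sup_{J\subset I,\ |J|\le\tau/\ell(N)}\ \sum_{K\le N}n_K(J).
\]
Then $\Phi_u(\tau)\le2\Phi_u(\tau/2)$. Also $\Phi_u(\tau)\to0$ as $\tau\to0$, since only finitely many $n_K$ are nonzero. If $|J|\le\tau/\ell(N)$ and $K>N$, then $n_K(J)\le\Phi_u(\tau)(1+\ell(K)/\ell(N))$. Summing against $N/K$, we find that for every interval $J$,
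\begin{equation}\label{NuPhi}
\nu_N(J)\lesssim\tau_0^{-1}\big(1+\Phi_u(\tau)\big)\big(1+|J|\ell(N)/\tau\big).
\end{equation}
By Proposition \ref{Apriori}, it is enough to find $A$ and $\tau_1$, independent of $u$ and $I$, such that $\Phi_u(\tau_1)\le A$.

Fix a large $A$ and suppose that no $\tau_1$ works. By repeated halving of $\tau$, we find solutions $u_k$ and $\tau_k\to0$ with $A<\Phi_{u_k}(\tau_k)\le2A$. Choose $N_k$ and $J_k$ with
\[
|J_k|\le\tau_k/\ell(N_k),\qquad\sum_{K\le N_k}n_K(J_k)>A .
\]
By \eqref{NuPhi}, the assumption \eqref{Seq} holds.

The frequencies with $K^2|J_k|<1$ contribute at most $2$ to the last sum. For each other $K$, a maximal $K^{-2}$-separated set of times counted by $n_K(J_k)$ has at least $n_K(J_k)/2$ elements. We thus obtain a separated family of $\lfloor A/2\rfloor-1$ $\lambda$-peaks of $u_k$, all with $|J_k|^{-1/2}\le K\le N_k$. As $k$ varies, they form $\lfloor A/2\rfloor-1$ frames. Along a subsequence, any two of these frames are equivalent or orthogonal.

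Apply Proposition \ref{Limit} to one frame in each equivalence class. By \eqref{Conv}, along a further subsequence the members of a class converge to a separated family of $\lambda$-peaks of a single Euclidean solution. By Lemma \ref{EucPeaks}, a class has at most $C(E,\lambda)$ members. By Proposition \ref{Limit}(ii) and Lemma \ref{Bessel}, there are at most $C(E,\lambda)$ classes. These bounds do not depend on $A$, which gives a contradiction for large $A$.
\end{proof}

\subsection{Stability and regularity}
Let $\|f\|_*=\sup_KK^{1/2}\|P_Kf\|_{L^2}$. On bounded subsets of $H^1$, this norm defines the same convergence as the $L^2$ norm.

\begin{proposition}\label{Stab}
For $E\ge1$ there is $\sigma>0$ such that any two solutions $u,v$, bounded by $E$ in $H^1$ on an interval $I$ with $|I|\le\sigma$, satisfy
\[
\|u(t)-v(t)\|_*\lesssim_E\|u(t_0)-v(t_0)\|_*^{1/2},\qquad t,t_0\in I .
\]
\end{proposition}

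\begin{proof}
Let $D=u-v$ and fix $N$. Let $J\subset I$ be an interval on which \eqref{Good} holds for both $u$ and $v$, and put $d=\max_{K\le N}K^{1/2}\|D_K\|_{V(J)}$. Then $\|D\|_{L^\infty(J:L^2)}\lesssim d+E/N$. By \eqref{Coef}, $[D]_{N',J}\lesssim(N')^{1/2}d$ for $N'\le N$.

Decompose $F(u)$ and $F(v)$ into pieces $\Pi_{N'}$. For $N'\le N$, the difference of the two pieces is a sum of five expressions of the same type, each with one factor $D$. We use \eqref{M1} and \eqref{M2} for these. For $N'>N$ we estimate the two pieces separately by \eqref{M2}, after cutting $J$ by Proposition \ref{Count}. For $K\le N$ and $w\in\W_K(J)$ this gives
\begin{multline*}
\Big|\int_J\langle F(u)-F(v),w\rangle\,dt\Big|\lesssim\frac{\sigma E^4}K\Big(d+\frac EN\Big)+\sum_{K/\Gamma<N'\le N}\frac{\eps^3Bd}{(N')^{1/2}}\\
+C(E,\eps)\sum_{N'>N}\frac{\ell(N')}{N'\ell(N)} .
\end{multline*}
Take $\eps$ and $\sigma$ small in terms of $E$. Then \eqref{Dual} gives $d\lesssim_E\|D(t_1)\|_*+N^{-1/2}$ for any $t_1\in J$. For $K>N$ we have $K^{1/2}\|D_K(t)\|_{L^2}\lesssim EN^{-1/2}$. Hence
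\[
\sup_{t\in J}\|D(t)\|_*\le C_E\big(\|D(t_1)\|_*+N^{-1/2}\big).
\]
By Proposition \ref{Count}, $O_E(1+\sigma\ell(N))$ such intervals connect $t_0$ to $t$. If $\sigma$ is small, iteration gives
\[
\|D(t)\|_*\lesssim_EN^{1/4}\big(\|D(t_0)\|_*+N^{-1/2}\big).
\]
We take $N\simeq1+\|D(t_0)\|_*^{-2}$, or let $N\to\infty$ if $D(t_0)=0$.
\end{proof}

\begin{proposition}\label{Reg}
Let $s>1$, and let $u$ be a smooth solution on a compact interval $I\ni0$ with $\|u\|_{L^\infty H^1}\le E$. Then
\[
X(I):=\Big(\sum_KK^{2s}\|u_K\|_{V(I)}^2\Big)^{\frac12}\le C\big(s,E,|I|,\|u(0)\|_{H^s}\big).
\]
\end{proposition}

\begin{proof}
Let $J=[t_0,t]$ satisfy \eqref{Good}. Lemma \ref{Transfer}, applied on $\ell(K)$ subintervals, gives $\|u_K\|_w\lesssim\ell(K)^{1/4}b_K(J)$ for $w\in\W_{N_1}(J)$. So for every $N'$,
\[
[u]_{N',J}\le\eps+C_sN^{(1-s)/2}X(J).
\]
By \eqref{Dual}, \eqref{M1}, \eqref{M2} and the conservation of mass,
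\[
X(J)\le C_{s,E}\|u(t_0)\|_{H^s}+C_s\big(\eps+N^{(1-s)/2}X(J)\big)^4X(J).
\]
Fix $\eps$ small in terms of $s$. Since $X(J)$ is continuous in $t$, we get $X(J)\le2C_{s,E}\|u(t_0)\|_{H^s}$, provided $N^{(s-1)/2}$ exceeds a large multiple of $\|u(t_0)\|_{H^s}$.

We iterate this, with $N$ fixed, over the $O_{s,E}(1+\sigma\ell(N))$ intervals which cover $[t_0,t_0+\sigma]$. If $\sigma=\sigma(s,E)$ is small, the total growth factor is $O_{s,E}(N^{(s-1)/4})$. The condition on $N$ therefore persists if $N^{(s-1)/4}$ is a large multiple of $1+\|u(t_0)\|_{H^s}$. This bounds $X([t_0,t_0+\sigma])$. As $\sigma$ depends only on $s$ and $E$, finitely many such steps, in both time directions, cover $I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Criterion}]
Uniqueness follows from Proposition \ref{Stab}. Smooth data have smooth local solutions, which conserve the mass and $\mathcal E$ and continue as long as the $H^2$ norm is bounded. They are global by Proposition \ref{Reg}.

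Let $u_0\in H^1$, and let $u^n$ be the solution with data $P_{\le n}u_0$. By Proposition \ref{Stab}, $u^n$ converges in $C([-T,T]:L^2)$ for every $T$. The limit $u$ is bounded and weakly continuous in $H^1$. It satisfies the equation, conserves mass, and obeys $\mathcal E(u(t))\le\mathcal E(u_0)$.

For the reverse inequality, fix $t$ and let $v^n$ be the smooth solution with $v^n(t)=P_{\le n}u(t)$. Proposition \ref{Stab}, applied to $u^n$ and $v^n$, shows that $v^n(0)\to u_0$ in $L^2$. Hence $\mathcal E(u_0)\le\lim\mathcal E(v^n(0))=\mathcal E(u(t))$.

Weak convergence in $H^1$ together with convergence of $\mathcal E$ implies strong convergence. Thus $u\in C(\R:H^1)$. Similarly, let $u^n$ now be solutions with $u^n(0)\to u_0$ in $H^1$, and let $t_n\to t$. Then $u^n(t_n)\to u(t)$ weakly by Proposition \ref{Stab}, and therefore strongly. This proves continuous dependence.

Finally, if $u_0\in H^s$, Proposition \ref{Reg} and Fatou's lemma give
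\[
\sum_KK^{2s}\sup_{|t|\le T}\|u_K(t)\|_{L^2}^2<\infty ,
\]
so $u\in C(\R:H^s)$.
\end{proof}

\section{The linear estimates}\label{SecLin}

The conclusions of Theorem \ref{Main} are invariant under dilations of the metric. We may therefore assume that the geodesic flow has period $2\pi$ in case (a), and that the circle is $\T=\R/2\pi\mathbb Z$ in case (b). It remains to prove that $M$ is admissible.

\subsection{Zoll manifolds}
If the geodesic flow of a closed manifold has period $2\pi$, there is an operator $\Lambda\ge0$, a function of $L$, with spectrum in a coset $\mathbb Z+\beta$, such that $L-\Lambda^2$ is bounded \cite{We,CdV}. In dimension three, this is the only property of Zoll manifolds used by Herr \cite{He}. His Corollary 3.7 contains (L1). His Lemma 3.5 gives $\|v\|_{L^5([0,1]\times M)}\lesssim K^{1/2}$ for $v$ as in Definition \ref{Adm}, and this implies (L2). Property (L3) follows from the next lemma.

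\begin{lemma}\label{Zoll}
On a closed manifold of dimension $d\ge2$ whose geodesic flow has period $2\pi$,
\[
\|P_{\le N}e^{itL}\|_{L^1\to L^\infty}\lesssim N^d\big((N^2|t|)^{-1/2}+|t|^{1/2}\big),\qquad0<|t|\le1 .
\]
\end{lemma}

\begin{proof}
By Bernstein's inequality, replacing $e^{itL}$ by $e^{it\Lambda^2}$ changes the kernel by $O(|t|N^d)$. We have
\[
P_{\le N}e^{it\Lambda^2}=\frac1{2\pi}\int_0^{2\pi}\Big(\sum_{\mu\in\mathbb Z+\beta,\ |\mu|\le CN}e^{it\mu^2-is\mu}\Big)P_{\le N}e^{is\Lambda}\,ds .
\]
By van der Corput's second derivative test, the sum is $O(|t|^{-1/2}+N|t|^{1/2})$. Since $\Lambda-\sqrt L=O(L^{-1/2})$, replacing $e^{is\Lambda}$ by $e^{is\sqrt L}$ changes the kernel of $P_{\le N}e^{is\Lambda}$ by $O(N^{d-1})$. So it suffices to prove
\begin{equation}\label{Wave}
\sup_{x,y}\int_0^{2\pi}\big|P_{\le N}e^{is\sqrt L}(x,y)\big|\,ds\lesssim N^{d-1}.
\end{equation}

The operator $P_{\le N}e^{is\sqrt L}$ is the convolution in $s$ of $e^{is\sqrt L}$ with $N\check\eta(N\cdot)$. Times outside a neighborhood of $[0,2\pi]$ contribute a uniformly smoothing operator. For bounded times, $e^{is\sqrt L}$ is a Fourier integral operator (see \cite{DG} and \cite[Sections 25.3 and 29.1]{Ho}). Up to a smooth function, its kernel is a finite sum of integrals
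\[
\int_{\R^d}e^{i\phi(s,x,y,\theta)}a(s,x,y,\theta)\,d\theta .
\]
Here $a$ is a symbol of order zero with small conic support, $\phi$ is real and homogeneous of degree one in $\theta$, and $|\partial_s\phi|\gtrsim|\theta|$ near the support of $a$.

Consider the part $|\theta|\simeq R$. Two integrations by parts in $|\theta|$ bound it by $R^d\int\langle R\phi(s,x,y,\vartheta)\rangle^{-2}d\vartheta$, where $\vartheta$ ranges over the relevant unit vectors. As $\phi$ is monotone in $s$, the norm of this part in $L^1_s$ is $O(R^{d-1})$. This suffices for $R\le N$. For $R>N$, we first integrate by parts $d$ times in the time variable of the convolution, which gains $(N/R)^d$. Summing over dyadic $R$ gives \eqref{Wave}.
\end{proof}

\subsection{Products}
Let $M=\Sigma\times\T$, with variables $(x,y)$, so that $L=L_\Sigma-\partial_y^2$. We use the following result. Skouloudis and Yu \cite{SY} had obtained a lossless bound on intervals of length $(\log N)^{-C}$, and the case of a full period is in \cite{DFGGL}.

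\begin{theorem}[{Xu, Yang and Zhang \cite[Theorem 1.2(i)]{XYZ}}]\label{Circle}
If $f\in L^2(\T)$ has at most $m$ nonzero Fourier coefficients, then for every bounded interval $J$,
\[
\|e^{it\partial_y^2}f\|_{L^6(J\times\T)}^6\lesssim\big(1+|J|\log(2+m)\big)\|f\|_{L^2}^6 .
\]
\end{theorem}

Write $|f|_\Sigma$ for the $L^2$ norm in $x$. Expanding in eigenfunctions of $L_\Sigma$ and using Minkowski's inequality, we get
\begin{equation}\label{Vec}
\big\||e^{itL}f|_\Sigma\big\|_{L^6(J\times\T)}\lesssim\|f\|_{L^2}
\end{equation}
if $|J|\lesssim1/\ell(K)$ and the $y$-frequencies of $f$ are $O(K)$.

\medskip

{\bf The kernel.} Let $S=\eta(\sqrt{L_\Sigma}/2K)\,\eta(|D_y|/4K)$. Let $\mathcal K(t)$ be $K^{-3}$ times the kernel of $S^2e^{itL}$, and put $r=\langle K^2t\rangle$. The kernel is a product of two factors. The factor on $\Sigma$ is always $O(K^2)$. By \cite[Lemma 2.5]{BGT1} it is $O(K^2/r)$ for $|t|\le c/K$, where $c=c(\Sigma)>0$. By Poisson summation and stationary phase, the factor on $\T$ is bounded by a constant times
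\[
Kr^{-1/2}\sum_{n\in\mathbb Z}\langle K(y-y'+2\pi n)/r\rangle^{-10}.
\]
Therefore
\begin{equation}\label{KerProd}
|\mathcal K(t)|\lesssim\begin{cases}r^{-3/2}\langle Kd(y,y')/r\rangle^{-10},&|t|\le c/K,\\ |t|^{1/2},&c/K\le|t|\le1.\end{cases}
\end{equation}
Since $P_K=P_KS^2$, this proves (L3).

We shall use \eqref{KerProd} through duality, as in Bourgain's level set arguments \cite{Bo1}. If $v=Sv$ is a free wave of norm at most $1$ and $p_i$ are points of space-time, then Schur's test gives
\begin{equation}\label{Gram}
K^{-3}\sum_i|v(p_i)|^2\le\max_i\sum_{i'}|\mathcal K(p_i,p_{i'})| .
\end{equation}

\medskip

{\bf Cells and boxes.} Properties (L1) and (L2) are trivial for bounded $K$, so we assume that $K$ is large. Fix $v$ as in Definition \ref{Adm} and an interval $I$ with $|I|\le1/\ell(K)$. Cut the time axis into intervals $I_j$ of length $K^{-2}$, and cut $\T$ into $K$ equal arcs. A \emph{cell} $q$ is the product of an interval $I_j$ which meets $I$ with an arc. Cover $\Sigma$ by balls $\mathcal B$ of radius $1/K$ with bounded overlap, and define
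\begin{gather*}
G(q,\mathcal B)=K^{-3/2}\sup\{|v(t,x,y)|:(t,y)\in q,\ t\in I,\ x\in\mathcal B\},\\
G(q)=\max_{\mathcal B}G(q,\mathcal B),\qquad\widetilde G(q)^2=\sum_{\mathcal B}G(q,\mathcal B)^2 .
\end{gather*}
Sobolev embedding and local elliptic estimates give $\widetilde G(q)^2\lesssim K^2\sum_Y\int_q|Yv|_\Sigma^2$. Here $Y$ runs over the products of distinct factors among $K^{-2}\partial_t$, $K^{-1}\partial_y$ and $K^{-2}L_\Sigma$, including the identity. Each $Yv$ is a free wave of norm $O(1)$, and $|q|\simeq K^{-3}$. By H\"older's inequality and \eqref{Vec},
\begin{equation}\label{Cells}
\sum_qG(q)^6\le\sum_q\widetilde G(q)^6\lesssim1 .
\end{equation}
For dyadic $1\le T\le cK$, group the cells into a grid of \emph{$T$-boxes}, each made of $T$ consecutive time intervals and $T$ consecutive arcs. A \emph{row} consists of the $T$ cells of a box which share a time interval. The next lemma is where the dispersion on $\Sigma$ gives a gain.

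\begin{lemma}\label{Box}
We have
\[
\sum_{\rm boxes}\Big(\sum_{q\in\rm box}G(q)^2\Big)^3\lesssim T^{5/2},\qquad\sum_{\rm rows}\Big(\sum_{q\in\rm row}G(q)^2\Big)^3\lesssim T^{3/2}.
\]
\end{lemma}

\begin{proof}
Choose one point above each cell of a box. By \eqref{KerProd}, the right-hand side of \eqref{Gram} is $O(\sum_{j\le T}j^{-1/2})=O(T^{1/2})$ for the box, and $O(1)$ for a row.

We now localize this bound. Let the box have time interval $J$, let $y_0$ be a point of its arc, and put $\omega(y)=\langle Kd(y,y_0)/T\rangle^{-2}$. By periodizing a band-limited Schwartz function, we find a trigonometric polynomial $\varphi(y)$ of degree at most $K/T$ such that $\varphi\ge1$ on the arc and $|\varphi^{(i)}|\lesssim(K/T)^i\omega$ for $i\le2$. Then $S(\varphi v)=\varphi v$ and
\[
(i\partial_t+L)(\varphi v)=-2\varphi'\partial_yv-\varphi''v .
\]
Apply Duhamel's formula from a time $t_0\in J$, use Minkowski's inequality and \eqref{Gram}, and average over $t_0$. Since $|J|=TK^{-2}$, we obtain
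\[
\sum_{q\in\rm box}G(q)^2\lesssim T^{1/2}\mathfrak m,\qquad\sum_{q\in\rm row}G(q)^2\lesssim\mathfrak m,
\]
where
\[
\mathfrak m=\frac1{|J|}\int_J\int_\T\omega^2\big(|v|_\Sigma+K^{-1}|\partial_yv|_\Sigma\big)^2\,dy\,dt .
\]
As $\int\omega^2\lesssim T/K$, H\"older's inequality gives
\[
\mathfrak m^3\lesssim T\int_J\int_\T\omega^2\big(|v|_\Sigma+K^{-1}|\partial_yv|_\Sigma\big)^6\,dy\,dt .
\]
Hence $\sum_{\rm boxes}\mathfrak m^3\lesssim T$ by \eqref{Vec}. The first estimate follows. For the second, the sum over the rows of one box is $O(\mathfrak m^2\cdot T^{1/2}\mathfrak m)$.
\end{proof}

{\bf Proof of (L1).} Let $\kappa=K/N+1/K$ and $Q(w)=K^{-4}\int_I\int_M|v|^4|w|^2$. We show that $Q(w)\lesssim\kappa^{1/24}$. The $y$-frequencies of $|v|^4$ lie in $[-8K,8K]$. By almost orthogonality, we may assume that those of $w$ lie in $[\xi,\xi+K)$ for some $\xi\in\mathbb Z$. By Galilean invariance,
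\[
|w(t,x,y)|=\big|e^{itL_\Sigma}Z(t,y+2\xi t)\big|(x),\qquad Z=e^{-it\partial_y^2}h,
\]
where $h=e^{-i\xi y}w(0)$ has $y$-frequencies in $[0,K)$. Put
\[
W(q)=K^{-1/2}\sup_q\big(|Z|_\Sigma+K^{-2}|\partial_tZ|_\Sigma\big).
\]
As in \eqref{Cells}, $\sum_qW(q)^6\lesssim1$. View $G$ and $W$ as step functions $G_j(y)$ and $W_j(y)$ on each time interval $I_j$. Then
\[
Q(w)\le K\sum_j\int_\T W_j^2\,\overline G_j\,dy,\qquad\overline G_j(y)=K^2\int_{I_j}G_j(y-2\xi t)^4\,dt .
\]
H\"older's inequality and \eqref{Cells} give $Q(w)\lesssim1$. So we may assume that $\kappa$ is small.

\smallskip

\emph{Case 1: $|\xi|\ge K\kappa^{-1/2}$.} Take a dyadic $T\simeq\kappa^{-1/2}$; note that $\kappa^{-1/2}\le K^{1/2}$. The function $\overline G_j$ is a moving average of $G_j^4$ over an interval whose length is at least a constant times that of a row. It is therefore dominated by a moving average of the function obtained by averaging $G_j^4$ on each row. Since $(\sum G^4)^2\le\sum G^2\sum G^6$, Lemma \ref{Box} and H\"older's inequality give
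\begin{align*}
K\sum_j\int_\T\overline G_j^{\,3/2}\,dy&\lesssim T^{-\frac12}\sum_{\rm rows}\Big(\sum_{q\in\rm row}G^4\Big)^{\frac32}\\
&\le T^{-\frac12}\Big(\sum_{\rm rows}\Big(\sum_{q\in\rm row}G^2\Big)^3\Big)^{\frac14}\Big(\sum_qG^6\Big)^{\frac34}\lesssim T^{-\frac18}.
\end{align*}
Thus $Q(w)\lesssim T^{-1/12}\simeq\kappa^{1/24}$.

\smallskip

\emph{Case 2: $|\xi|<K\kappa^{-1/2}$.} Then $|\xi|+K\le N/4$, so the spectrum of $h$ with respect to $\sqrt{L_\Sigma}$ lies in $[N/4,\infty)$. We claim that for $g\in L^2(\Sigma)$ with such a spectrum,
\begin{equation}\label{Smooth}
K^2\int_{I_j}\int_{\mathcal B}|e^{itL_\Sigma}g|^2\lesssim\kappa\|g\|_{L^2}^2 .
\end{equation}
We use the localized spectral cluster bound
\[
\big\|\mathbf 1_{\mathcal B}\mathbf 1_{[n,n+1)}(\sqrt{L_\Sigma})\big\|_{L^2\to L^2}^2\lesssim1/K,\qquad n\ge K,
\]
which holds on any closed manifold \cite{So} (compare \cite[Lemma 2.3]{PTW}). Cut the spectrum of $L_\Sigma$ into intervals of length $K^2$. Majorize $\mathbf 1_{I_j}$ by a bump whose Fourier transform is supported in $[-K^2,K^2]$. The resulting pieces are almost orthogonal in time. Each piece meets $O(1+K^2/N)$ clusters, so \eqref{Smooth} follows from the Cauchy--Schwarz inequality.

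Write $Z(t,y)$, $t\in I_j$, as its value at the left endpoint plus the integral of $\partial_tZ$. Then \eqref{Smooth} and Minkowski's inequality give
\[
K^2\int_{I_j}\int_{\mathcal B}|e^{itL_\Sigma}Z(t,y)|^2\lesssim\kappa KW_j(y)^2 .
\]
As $t$ runs over $I_j$, the point $(t,y-2\xi t)$ visits $O(\kappa^{-1/2})$ cells. On each of them $\sum_{\mathcal B}G(q,\mathcal B)^4\le\widetilde G(q)^4$. By H\"older's inequality,
\[
Q(w)\lesssim\kappa\cdot\kappa^{-1/2}\Big(\sum_q\widetilde G^6\Big)^{\frac23}\Big(\sum_qW^6\Big)^{\frac13}\lesssim\kappa^{1/2}.
\]
This proves (L1).

\medskip

{\bf Proof of (L2).} Let $0<\lambda<1/2$. By \eqref{Cells},
\[
K^{-4}\int_I\int_M|v|^6\mathbf 1_{\{|v|\le\lambda K^{3/2}\}}\lesssim\sum_q\min(G,\lambda)^4\widetilde G^2\lesssim\Big(\sum_q\min(G,\lambda)^6\Big)^{\frac23}.
\]
There are $O(K^3)$ cells, so those with $G\le\lambda/K$ contribute $O(\lambda^6)$ to the last sum. Sort the others into the classes $\mathcal C_\mu=\{q:\mu<G(q)\le2\mu\}$, with $\mu$ dyadic and $\lambda/K\lesssim\mu\lesssim1$. Fix a large $T_0$. Call $q\in\mathcal C_\mu$ \emph{crowded} if, for some dyadic $T\in[T_0,cK]$, its $T$-box contains at least $T^{7/5}$ cells of $\mathcal C_\mu$. Otherwise call it \emph{sparse}.

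If a $T$-box contains $n_\mu$ cells of $\mathcal C_\mu$, then
\[
\sum_{\mu:\,n_\mu\ge T^{7/5}}\mu^6n_\mu\le T^{-14/5}\sum_\mu(\mu^2n_\mu)^3\le T^{-14/5}\Big(\sum_{q\in\rm box}G^2\Big)^3 .
\]
By Lemma \ref{Box}, the crowded cells contribute $O(\sum_{T\ge T_0}T^{5/2-14/5})=O(T_0^{-3/10})$.

For every $T\le cK$, a $T$-box contains at most $T_0T^{7/5}$ sparse cells of $\mathcal C_\mu$. Above each of these cells choose a point, with time in $I$, where $|v|>\mu K^{3/2}$. Suppose that $n$ of the points lie in a time interval of length $c_1\mu^4$, and apply \eqref{Gram} to them. By \eqref{KerProd}, the pairs with time difference at most $c/K$ contribute $O(\sum_TT^{-3/2}T_0T^{7/5})=O(T_0)$. The other pairs contribute $O(nc_1^{1/2}\mu^2)$. Thus
\[
n\mu^2\lesssim T_0+c_1^{1/2}n\mu^2,
\]
and $n\lesssim T_0\mu^{-2}$ if $c_1$ is small. So $\mathcal C_\mu$ has $O(T_0\mu^{-2}(1+|I|\mu^{-4}))$ sparse cells. Altogether,
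\[
\sum_q\min(G,\lambda)^6\lesssim T_0^{-3/10}+T_0\lambda^4+T_0|I|\log(K/\lambda).
\]
If $|I|\le\tau/\ell(K)$, we make this small by choosing $T_0$, then $\lambda$, then $\tau$. This proves (L2) and completes the proof of Theorem \ref{Main}.

\subsection{The standard $\Sp^2\times\Sp^1$}
Here Theorem \ref{Circle} is not needed. Property (L1) is contained in \cite[Proposition 2.6]{HS}, and (L3) follows from \eqref{KerProd}. For (L2), Lemma \ref{Zoll} with $d=2$ improves the second bound in \eqref{KerProd} to $|\mathcal K(t)|\lesssim|t|$.

Let $\mu\lesssim1$ and $|J|=c_1\mu^2$, and let $\Omega\subset J\times M$ be the set where $|v|>\mu K^{3/2}$. Cut $J$ into intervals of length at most $c/K$. On each of them the Euclidean $L^{10/3}_{t,x}$ Strichartz estimate holds \cite{BGT1}. We test $v$ against $\mathbf 1_\Omega v/|v|$. Using this estimate for equal or adjacent intervals, and the kernel bound for the other pairs, we get
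\[
\mu^2K^3|\Omega|^2\lesssim|\Omega|^{7/5}+c_1\mu^2K^3|\Omega|^2 .
\]
For small $c_1$ this gives $|\Omega|\lesssim\mu^{-10/3}K^{-5}$. On a unit time interval, the level set therefore has measure $O(\mu^{-16/3}K^{-5})$. Since $16/3<6$, summing over dyadic $\mu\le\lambda$ proves (L2).

\begin{thebibliography}{99}

\bibitem{Bo1} J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I, Geom. Funct. Anal. 3 (1993).

\bibitem{Bo2} J. Bourgain, Global wellposedness of defocusing critical nonlinear Schr\"odinger equation in the radial case, J. Amer. Math. Soc. 12 (1999).

\bibitem{BGT1} N. Burq, P. G\'erard and N. Tzvetkov, Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds, Amer. J. Math. 126 (2004).

\bibitem{BGT2} N. Burq, P. G\'erard and N. Tzvetkov, Multilinear eigenfunction estimates and global existence for the three dimensional nonlinear Schr\"odinger equations, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).

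\bibitem{CH} X. Chen and J. Holmer, The derivation of the $\T^3$ energy-critical NLS from quantum many-body dynamics, Invent. Math. 217 (2019).

\bibitem{CHS} X. Chen, J. Holmer and S. Shen, Uniqueness of global weak solutions for the defocusing energy-critical NLS, arXiv:2611.14175.

\bibitem{CdV} Y. Colin de Verdi\`ere, Sur le spectre des op\'erateurs elliptiques \`a bicaract\'eristiques toutes p\'eriodiques, Comment. Math. Helv. 54 (1979).

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, Global well-posedness and scattering for the energy-critical nonlinear Schr\"odinger equation in $\R^3$, Ann. of Math. 167 (2008).

\bibitem{DFGGL} Y. Deng, C. Fan, S. Guo, Z. Guo and Y. Luo, Sharp Strichartz estimates on the one-dimensional torus, arXiv:2609.18670.

\bibitem{DZZ} Y. Deng, Y. Zhang and Z. Zhao, Sharp bilinear eigenfunction estimate, anisotropic Strichartz estimate, and energy-critical NLS, arXiv:2509.09565.

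\bibitem{DG} J. Duistermaat and V. Guillemin, The spectrum of positive elliptic operators and periodic bicharacteristics, Invent. Math. 29 (1975).

\bibitem{HHK} M. Hadac, S. Herr and H. Koch, Well-posedness and scattering for the KP-II equation in a critical space, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).

\bibitem{He} S. Herr, The quintic nonlinear Schr\"odinger equation on three-dimensional Zoll manifolds, Amer. J. Math. 135 (2013).

\bibitem{HK} S. Herr and B. Kwak, Strichartz estimates and global well-posedness of the cubic NLS on $\T^2$, Forum Math. Pi 12 (2024).

\bibitem{HS} S. Herr and N. Strunk, The energy-critical nonlinear Schr\"odinger equation on a product of spheres, Math. Res. Lett. 22 (2015).

\bibitem{HTT} S. Herr, D. Tataru and N. Tzvetkov, Global well-posedness of the energy-critical nonlinear Schr\"odinger equation with small initial data in $H^1(\T^3)$, Duke Math. J. 159 (2011).

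\bibitem{Ho} L. H\"ormander, The Analysis of Linear Partial Differential Operators IV, Springer, 1985.

\bibitem{IP} A. D. Ionescu and B. Pausader, The energy-critical defocusing NLS on $\T^3$, Duke Math. J. 161 (2012).

\bibitem{KeTa} M. Keel and T. Tao, Endpoint Strichartz estimates, Amer. J. Math. 120 (1998).

\bibitem{Ke} S. Keraani, On the defect of compactness for the Strichartz estimates of the Schr\"odinger equations, J. Differential Equations 175 (2001).

\bibitem{KV} R. Killip and M. Visan, Nonlinear Schr\"odinger equations at critical regularity, Clay Math. Proc. 17 (2013).

\bibitem{KoTa} H. Koch and D. Tataru, Dispersive estimates for principally normal pseudodifferential operators, Comm. Pure Appl. Math. 58 (2005).

\bibitem{Kw} B. Kwak, Global well-posedness of the energy-critical nonlinear Schr\"odinger equations on $\T^d$, arXiv:2411.18163.

\bibitem{PTW} B. Pausader, N. Tzvetkov and X. Wang, Global regularity for the energy-critical NLS on $\Sp^3$, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 31 (2014).

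\bibitem{SY} N. Skouloudis and J. Yu, Strichartz estimates and small-mass global well-posedness for the periodic quintic NLS in 1D, arXiv:2606.00389.

\bibitem{So} C. D. Sogge, Localized $L^p$-estimates of eigenfunctions: a note on an article of Hezari and Rivi\`ere, Adv. Math. 289 (2016).

\bibitem{St} N. Strunk, Global well-posedness of the energy-critical defocusing NLS on rectangular tori in three dimensions, Differential Integral Equations 28 (2015).

\bibitem{TV} N. Tzvetkov and N. Visciglia, Small data scattering for the nonlinear Schr\"odinger equation on product spaces, Comm. Partial Differential Equations 37 (2012).

\bibitem{We} A. Weinstein, Asymptotics of eigenvalue clusters for the Laplacian plus a potential, Duke Math. J. 44 (1977).

\bibitem{XYZ} F. Xu, B. Yang and L. Zhang, Sharp Strichartz estimates and global well-posedness for the periodic quintic nonlinear Schr\"odinger equation, arXiv:2612.46708.

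\end{thebibliography}

\end{document}
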